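\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}\newcommand{\T}{\mathbb T}\newcommand{\K}{\mathbb K}
\newcommand{\bH}{\mathbb H}\newcommand{\bS}{\mathbb S}
\newcommand{\bP}{\mathbb P}\newcommand{\bE}{\mathbb E}
\newcommand{\cA}{\mathcal A}\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}\newcommand{\cZ}{\mathcal Z}\newcommand{\cI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fk}{\mathfrak k}\newcommand{\g}{\mathfrak g}
\newcommand{\one}{\mathbf 1}\newcommand{\eps}{\varepsilon}
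\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\hG}{\widehat G}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\U}{U}\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\ball}{ball}

\title{A uniqueness theorem for the unitary\\ representations of loop groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a simply connected compact simple Lie group with center $Z$, let
$G=C^\infty(\bS^1,K)$ be its loop group, and let $\hG$ be the universal central
extension of $G$. We study arbitrary continuous unitary representations of $\hG$,
with no energy or smoothness condition. The main result is that two such
representations with the same non-zero level, on which $Z$ acts by the same
character, are weakly equivalent. In particular, each of them generates the same
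$C^*$-algebra as an irreducible highest or lowest weight representation. At level
zero, a non-trivial factor representation whose support has no isolated points is
determined up to weak equivalence by its support and its central character.

We also show that every continuous unitary representation of $G$ is weakly
contained in the direct sum of the finite dimensional ones. Hence the continuous
positive definite functions on $G$ are limits of completely positive polynomials on
the unit ball of the algebra of smooth matrix valued loops.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:1}

Let $K$ be a simply connected compact Lie group with simple Lie algebra $\fk$ and
center $Z$. Its {\it loop group} is
\[ G:=C^\infty(\bS^1,K). \]
For $K=\U_n(\bH)$ this is the unitary group $\U(\cA)$ of the real involutive algebra
$\cA=C^\infty(\bS^1,M_n(\bH))$. Belti\c t\u a and Neeb \cite{BN15} proposed to approach
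the unitary representations of groups $\U(\cA)$, and of gauge groups in particular,
through completely positive functions on the unit ball of $\cA$. They described the
representations obtained as boundary values of such functions.

Loop groups have many other representations. There are the projective highest
weight representations (\cite{PS86}), the energy representation (\cite{AHT81}),
infinite tensor products of evaluation representations, and tensor products of all
these. The classification of the irreducible projective unitary representations of
gauge groups is recorded as an open problem in \cite{JN15}, and the known
classification theorems assume norm continuity, positive energy or finite weight
multiplicities. Infinite tensor products suggest that, without such an assumption, a
list up to unitary equivalence is not to be expected. The usual substitute is a
classification up to weak equivalence. We show that for loop groups it has a very
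simple form.

Some terminology is needed for the statement. By a {\it representation} we always
mean a strongly continuous unitary one. We write $\rho\prec\pi$, and say that $\rho$ is
{\it weakly contained} in $\pi$, if every function $\la\rho(\cdot)\xi,\xi\ra$ can be
approximated, uniformly on compact sets, by finite sums of functions
$\la\pi(\cdot)\eta,\eta\ra$. If $\rho\prec\pi\prec\rho$, the two representations are
{\it weakly equivalent}. Let $\T\to\hG\to G$ be the universal central extension.
A representation $\pi$ of $\hG$ has {\it level} $\ell\in\Z$ if $\pi(z)=z^\ell\one$ for
$z\in\T$. Its {\it support} $S\subseteq\bS^1$ consists of the points in every
neighborhood of which the loops act non-trivially (Definition~\ref{def:supp}).
A subset of $\bS^1$ is {\it perfect} if it is closed, non-empty and without isolated
points. We put
\[ Z_S:=\{g\in\hG : g(S)\subseteq Z\}. \]
If the level is non-zero, or if $\pi$ is a representation of $G$ with finite kernel,
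then $S=\bS^1$ and $Z_S\cong\T\times Z$.

\begin{thm}\label{thm:intro}
Let $\pi$ be a non-zero representation of $\hG$ with support $S$. Assume that $\pi$ has
non-zero level and is scalar on $Z$, or that $\pi$ is a factor representation and $S$ is
perfect. Then $Z_S$ acts in $\pi$ by a character $\chi$, and the following conditions
on an arbitrary representation $\rho$ of $\hG$ are equivalent:
\begin{itemize}
\item[\rm(i)] $\rho$ is weakly contained in $\pi$.
\item[\rm(ii)] $\|\sum_j c_j\rho(g_j)\|\le\|\sum_j c_j\pi(g_j)\|$ for all finite
families $c_j\in\C$, $g_j\in\hG$.
\item[\rm(iii)] $\rho(g)=\chi(g)\one$ for every $g\in Z_S$.
\end{itemize}
In particular, the pair $(S,\chi)$ determines $\pi$ up to weak equivalence.
\end{thm}

Thus the irreducible representations of a given non-zero level fall into exactly
$|Z|$ weak equivalence classes, and every class contains a highest or lowest weight
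representation (Corollary~\ref{cor:level}). For $K$ of type $E_8$, $F_4$ or $G_2$ there
is only one class at each non-zero level. Of a highest weight, only its coset
modulo the root lattice remains visible.

The second result concerns all representations of level zero, whatever their support.

\begin{thm}\label{thm:intro2}
Every representation of $G$ is weakly contained in the direct sum of the finite
dimensional representations
$g\mapsto\tau_1(g(x_1))\otimes\cdots\otimes\tau_m(g(x_m))$, where $x_j\in\bS^1$ and the
$\tau_j$ are irreducible representations of $K$.
\end{thm}

The representations in Theorem~\ref{thm:intro2} extend to the ball. So the boundary
values considered in \cite{BN15} are dense in the whole unitary representation
theory of $G$ (Section~\ref{sec:7}).

Theorem~\ref{thm:intro} rests on two statements which point in opposite directions.
\begin{itemize}
\item {\it Approximation} (Theorem~\ref{thm:approx}). A representation which is trivial
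on $Z_S$ is weakly contained in a sum of tensor products of the adjoint
evaluation representations $\sigma_x(g)=\Ad(g(x))$, $x\in S$.
\item {\it Absorption} (Theorem~\ref{thm:abs}). For $\pi$ as in
Theorem~\ref{thm:intro} and $x\in S$, we have $\sigma_x\otimes\pi\prec\pi$.
\end{itemize}
Absorption is the main point. From the generators of $\pi$ we build bounded operators
which are localized near $x$ and almost intertwine a part of $\sigma_x\otimes\pi$ with a
multiple of $\pi$. The largest part which can be reached in this way is a random
subspace $P(x)$ of $\fk_\C$. If it were a proper subspace, the continuity of $\pi$ would
prevent it from depending smoothly on $x$. The first divided difference of $P$ which
blows up then produces new intertwiners, transversal to $P(x)$, and this is a
contradiction.

For abelian $K$, the prototype of Theorem~\ref{thm:intro} is Slawny's theorem that all
representations of the Weyl relations generate the same $C^*$-algebra (\cite{Sl72}).
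Its proof uses the dual group, which is not available here. The closest non-abelian
result known to us is algebraic: Biswal and Sierra \cite{BS21} show that the
enveloping algebra of a centrally extended loop algebra becomes simple when the
center is set equal to a non-zero scalar. This gives no information on norms or
positivity. Our approximation argument follows the pattern of Hulanicki's theorem
(\cite[App.~G]{BHV08}) and of Bekka's work on amenable representations (\cite{Be90}).
The measures it uses are $C^k$-versions of the asymptotically invariant Wiener
measures of M.-P.~and P.~Malliavin (\cite{MM92}; see \cite{Pe20} for loops of finite
energy). Asymptotically central covariant operators, as in our absorption argument,
are a familiar tool for actions of compact groups on $C^*$-algebras (\cite{BEK93}).

Section~\ref{sec:2} contains the definitions and the examples. In
Section~\ref{sec:3} we construct almost invariant measures and use them to produce
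vectors with Lipschitz orbit maps. Approximation is proved in Section~\ref{sec:4} and
absorption in Section~\ref{sec:5}. Section~\ref{sec:6} derives
Theorem~\ref{thm:intro} and the classification, and Section~\ref{sec:7} returns to
completely positive functions. Two perturbation estimates are proved in the appendix.

\section{Basic concepts}\label{sec:2}

This section fixes the notation for loop groups and for weak containment. We then
define diffuse representations, the class for which the main theorem will be proved,
and give examples for all values of their invariants.

\subsection*{Loop groups}

We put $\bS^1=\R/2\pi\Z$ and $\g=C^\infty(\bS^1,\fk)$, and regard $K$ as a group of
unitary matrices. For $k\in\N$, let $\|\cdot\|_k$ be a submultiplicative $C^k$-norm on
matrix valued loops. The groups $G_k:=C^k(\bS^1,K)$ are Polish, and $G_\infty:=G$ is
dense in each of them. The letter $c$ denotes constants which may change from line to
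line.

The extension $\hG$ is a connected, locally exponential Fr\'echet--Lie group with Lie
algebra $\g\oplus\R$. It splits uniquely over the constant loops. For $g\in\hG$, we
write $g(x)$ for the values of the underlying loop, and for $w\in\g$ we put
$\exp w:=\exp(w,0)$. With the basic inner product on $\fk$, the adjoint action is
\begin{equation}\label{eq:ad}
\Ad(g)^{-1}(w,t)=\big(\Ad(g)^{-1}w,\ t+\theta_g(w)\big),\qquad
\theta_g(w):=\frac1{2\pi}\int_{\bS^1}\la g'g^{-1},w\ra
\end{equation}
(\cite[Ch.~4]{PS86}). In particular, $\T\times Z$ is central in $\hG$.

For a representation $(\pi,\cH)$ of level $\ell$, let $J(w)$ be the skew-adjoint
generator of $t\mapsto\pi(\exp tw)$. Then
\begin{equation}\label{eq:cov}
\pi(g)^{-1}J(w)\pi(g)=J(\Ad(g)^{-1}w)+i\ell\,\theta_g(w)\one .
\end{equation}
If $u,v\in\g$ take their values in the same line of $\fk$, then \eqref{eq:cov} is a Weyl
relation between $J(u)$ and $J(v)$. For $\xi$ in both domains, Heisenberg's inequality
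reads
\begin{equation}\label{eq:heis}
\frac{|\ell|}{2\pi}\Big|\int\la u',v\ra\Big|\,\|\xi\|^2\le 2\|J(u)\xi\|\,\|J(v)\xi\|.
\end{equation}

\begin{lem}\label{lem:dense}
Let $S\subseteq\bS^1$ be perfect, $Z_0\subseteq Z$ a subgroup and $1\le k\le\infty$.
Every $\gamma\in G_k$ with $\gamma(S)\subseteq Z_0$ is a limit in $G_k$ of smooth loops
which map a neighborhood of $S$ into $Z_0$.
\end{lem}

\begin{proof}
It suffices to treat finite $k$. Near $S$ we have $\gamma=z\exp v$, where $z$ is locally
constant with values in $Z_0$ and $v$ is a $C^k$-function vanishing on $S$. As $S$ has no
isolated points, $v',\dots,v^{(k)}$ also vanish on $S$. Hence
$v^{(j)}=o(\delta^{k-j})$ on the $3\delta$-neighborhood of $S$. Let $f_\delta$ be a
smooth function supported in this neighborhood, equal to $1$ on the
$\delta$-neighborhood, with $f_\delta^{(j)}=O(\delta^{-j})$. Then
$\|f_\delta v\|_k\to0$. The loops $\gamma\exp(-f_\delta v)$ therefore tend to $\gamma$,
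and they coincide with $z$ near $S$. This property survives if we mollify them and
project back to $K$ from a tubular neighborhood.
\end{proof}

\subsection*{Weak containment}

Weak containment is clearly transitive. Since $\hG$ is not locally compact, we recall
why its other formal properties hold for every topological group
(cf.\ \cite[App.~F]{BHV08}).

\begin{lem}\label{lem:weak}
Let $\rho$ and $\pi$ be representations. The set $E$ of vectors $\xi$ for which
$\la\rho(\cdot)\xi,\xi\ra$ can be approximated as in the definition of $\rho\prec\pi$ is
a closed invariant subspace. Consequently, weak containment is preserved by direct
sums, and $\rho\prec\pi$ implies $\rho\otimes\tau\prec\pi\otimes\tau$ for every $\tau$.
\end{lem}

\begin{proof}
The set $E$ is closed and stable under the operators $\sum_jc_j\rho(g_j)$, so it
contains the cyclic subspace of each of its elements. It is stable under the
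commutant, because a positive definite function dominated by a multiple of
$\la\rho(\cdot)\xi,\xi\ra$ is the coefficient of a vector in the cyclic subspace of
$\xi$. Let $\xi,\eta\in E$ and let $p$ be the projection onto the cyclic subspace of
$\xi$. The coefficient of $\xi+\eta$ is the sum of those of $\xi+p\eta\in E$ and
$(\one-p)\eta\in E$. Hence $E$ is a subspace. For the last assertions it is now enough
to test vectors in one summand, respectively elementary tensors.
\end{proof}

\subsection*{Supports and central characters}

\begin{defn}\label{def:supp}
Let $(\pi,\cH)$ be a representation of $\hG$ of level $\ell$. For an open subset
$O\subseteq\bS^1$, let $\cH^O$ be the space of vectors fixed by all $\pi(\exp w)$ with
$\supp w\subseteq O$.

(a) The {\it support} $S$ of $\pi$ is the set of all $x\in\bS^1$ such that
$\cH^O\ne\cH$ for every open neighborhood $O$ of $x$.

(b) We call $\pi$ {\it diffuse} if $S$ is perfect and $\cH^O=\{0\}$ for every open set
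$O$ which meets $S$.

(c) If $Z_S$ acts by scalars, the resulting character of $Z_S$ is the {\it central
character} of $\pi$.
\end{defn}

\begin{lem}\label{lem:diffuse}
Let $\pi$ be a non-zero representation of level $\ell$ with support $S$.
\begin{itemize}
\item[\rm(a)] If $\ell\ne0$, then $\pi$ is diffuse and $S=\bS^1$.
\item[\rm(b)] If $\ell=0$ and $S$ is perfect, then $\pi(g)=\one$ whenever $g|_S=\one$.
\item[\rm(c)] If $\pi$ is a factor representation and $S$ is perfect, then $\pi$ is
diffuse and has a central character.
\end{itemize}
\end{lem}

\begin{proof}
(a) Apply \eqref{eq:heis} to a vector in $\cH^O$, with $u$ and $v$ supported in $O$.

(b) By Lemma~\ref{lem:dense} we may assume that $g=\one$ near $S$. Then $g$ is a finite
product of loops with compact support in intervals disjoint from $S$. Since $K$ is
simply connected, each factor can be deformed to $\one$ inside its interval. It is
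therefore a product of loops $\exp w$ with $\supp w\cap S=\emptyset$. For a fine
partition of unity $(f_j)$ we have $\exp w=\prod_j\exp(f_jw)$ in $G$, and all these
factors act trivially.

(c) For $\ell\neq0$ this follows from (a). Let $\ell=0$. By \eqref{eq:ad}, the space
$\cH^O$ is invariant under $\pi(\hG)$, and it is also invariant under the commutant.
So it is $\{0\}$ or $\cH$. For $g\in Z_S$ and $h\in\hG$, the commutator of $g$ and $h$ is
trivial on $S$. By (b), $\pi(g)$ is central, hence scalar.
\end{proof}

For $S=\bS^1$, a central character is thus a pair consisting of a level and a character
of $Z$. For a perfect set $S\ne\bS^1$ the level is zero, and a central character is a
character of the discrete group $C(S,Z)$. The first two examples show that all these
characters occur.

\begin{ex}\label{ex:hw}
For $\ell>0$, the irreducible positive energy representations $\pi_{\ell,\lambda}$ of level
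$\ell$ correspond to the dominant weights $\lambda$ of $K$ whose value on the coroot of
the highest root is at most $\ell$. They have dense spaces of smooth vectors
(\cite[Ch.~9]{PS86}, \cite{GW84}), and $Z$ acts by $\lambda|_Z$. Every character of $Z$
is the restriction of a weight which is minuscule or zero, so it occurs at every level
$\ell>0$. The conjugate representations cover the negative levels.
\end{ex}

\begin{ex}\label{ex:dipole}
Let $S$ be perfect. For $a,b\in S$ and an irreducible representation $\tau$ of $K$,
let $G$ act on the operators on the space of $\tau$ by
$B\mapsto\tau(g(a))B\tau(g(b))^{-1}$. We call this representation a {\it dipole}. The
coefficient of the normalized identity operator differs from $1$ by at most
$c_\tau\|g'\|_\infty|a-b|$. If $\sum_j|a_j-b_j|<\infty$ and the $\tau_j$ belong to a finite
set, then the infinite tensor product of these dipoles along the identity operators is a
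continuous representation of $G$.

Take one dipole for every component $(a_j,b_j)$ of $\bS^1\setminus S$, and one evaluation
representation at some $x_0\in S$. The homomorphism
\[ C(S,Z)\to Z\times\textstyle\bigoplus_jZ,\qquad
z\mapsto\big(z(x_0),(z(a_j)z(b_j)^{-1})_j\big) \]
is injective. Since characters extend from subgroups, a suitable choice of
the representations of $K$ yields any prescribed character of $C(S,Z)$.

We add further dipoles with $\tau=\Ad$ and pairwise distinct end points in $S$, in such
a way that every open set $O$ meeting $S$ contains infinitely many of them. Let $\pi$ be
the resulting tensor product, and let $\eta$ be a unit vector which differs from the
reference vector in only finitely many factors. By prescribing the values of $w$ at
the end points of many of the other dipoles in $O$, we can make
$|\la\pi(\exp w)\eta,\eta\ra|$ arbitrarily small with $\supp w\subseteq O$. These vectors
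$\eta$ are dense in the unit sphere, so $\cH^O=\{0\}$. Hence $\pi$ is diffuse with
support $S$.
\end{ex}

\begin{ex}\label{ex:energy}
The following representations are diffuse, with support $\bS^1$ and trivial central
character.

(a) The energy representation, which is the Gaussian representation associated with
the affine action $\alpha\mapsto\Ad(g)\alpha+g'g^{-1}$ on $L^2(\bS^1,\fk)$. The loops
supported in an interval have unbounded orbits, so they have no non-zero fixed vector
(\cite{DH00}).

(b) The representation $\pi_{\ell,\lambda}\otimes\overline{\pi_{\ell,\lambda}}$. Here we use
that no non-zero Hilbert--Schmidt operator commutes with a Weyl pair.
\end{ex}

\section{Almost invariant measures and regular vectors}\label{sec:3}

We first construct probability measures on $G_k$ which are almost invariant under left
translation by smooth loops. They serve as a substitute for the Haar measure of a
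compact group. As a first application, we show that the vectors with Lipschitz orbit
maps are dense in every representation of a fixed level. Norms of measures are total
variation norms.

\subsection{Measures on the groups $G_k$}

\begin{prop}\label{prop:measure}
For every $k\in\N$ there are Borel probability measures $\nu_N$, $N\in\N$, on $G_k$ and a
continuous function $q\colon G\to[0,\infty)$ such that
\[ \|g\nu_N-\nu_N\|\le N^{-1/2}q(g)\quad\mbox{for}\quad g\in G,\]
and $q(\exp w)\le c\|w\|_{k+2}$ for $\|w\|_{k+2}\le1$.
\end{prop}

\begin{proof}
Put $m:=k+1$ and $D:=\one+N^{-1}\frac{d}{dx}$. On $L^2(\bS^1,\fk)$, the operator $D^{-1}$
is a contraction whose Hilbert--Schmidt norm satisfies
\[ \|D^{-1}\|_{\rm HS}^2=\dim\fk\cdot\sum_{j\in\Z}(1+j^2/N^2)^{-1}\le cN. \]
Let $W$ be $\fk$-valued white noise on $\bS^1$. It lies almost surely in the Sobolev
space $H^{-1}$, so that $\alpha:=N^{1/2}D^{-m}W$ lies in $H^k\subseteq C^{k-1}$.
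The gauge transform $g\cdot\alpha:=\Ad(g)\alpha+g'g^{-1}$ equals $N^{1/2}D^{-m}(BW+b)$,
where
\[ B=D^m\Ad(g)D^{-m},\qquad b=N^{-1/2}D^m(g'g^{-1}). \]
By the Leibniz rule,
\[ B-\Ad(g)=\sum_{j=1}^m\binom mjN^{-j}\Ad(g)^{(j)}D^{-j}, \]
where $\Ad(g)^{(j)}$ denotes multiplication by the $j$th derivative of
$x\mapsto\Ad(g(x))$. Hence
\[ \|B-\Ad(g)\|_{\rm HS}+\|b\|_{L^2}\le cN^{-1/2}
\Big(\|g'g^{-1}\|_m+\max_{1\le j\le m}\|\Ad(g)^{(j)}\|_\infty\Big). \]
As $\Ad(g)$ is orthogonal, Lemma~\ref{lem:gauss} shows that the laws of $\alpha$ and
$g\cdot\alpha$ have distance at most $N^{-1/2}q(g)$, where $q(g)$ is a constant multiple
of the last bracket.

It remains to pass from $\alpha$ to a loop. Let $a\in K$ be Haar distributed and
independent of $\alpha$, and let $\gamma\colon\R\to K$ solve $\gamma'\gamma^{-1}=\alpha$,
$\gamma(0)=a$. Then $\gamma(x+2\pi)=\gamma(x)h$ with $h=\gamma(0)^{-1}\gamma(2\pi)$. Choose a
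Borel right inverse $\log\colon K\to\fk$ of the exponential function. Then
\[ \tilde\gamma(x):=\gamma(x)\exp\Big(-\frac{x}{2\pi}\log h\Big) \]
is a random element of $G_k$, and we define $\nu_N$ as its law. If $(a,\alpha)$ is
replaced by $(g(0)a,g\cdot\alpha)$, then $\gamma$ is replaced by $g\gamma$, the element $h$ is
unchanged, and $\tilde\gamma$ becomes $g\tilde\gamma$. This proves the estimate.
\end{proof}

\subsection{Regular vectors}

\begin{defn}
Let $(\pi,\cH)$ be a representation of level $\ell$. A vector $\xi\in\cH$ is {\it regular
of order $k\in\N$} if $\|\pi(\exp w)\xi-\xi\|\le c\|w\|_k$ for some $c$ and all $w\in\g$.
\end{defn}

\begin{rem}\label{rem:reg}
(a) A regular vector $\xi$ of order $k$ lies in the domain of every $J(w)$, and
$\|J(w)\xi\|\le c\|w\|_k$. The map $w\mapsto J(w)\xi$ is linear, because
\[ \exp(tw)\exp(tw')=\exp(t(w+w'))\exp(O(t^2)) \]
in $\hG$. By \eqref{eq:cov}, the regular vectors of order $k$ form an invariant subspace.
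Smooth vectors are regular.

(b) Let $\rho$ be a representation of $G$, and let $\xi$ be a vector whose orbit map is
continuous at $\one$ for the $C^k$-topology, for instance a regular vector of order $k$.
On the cyclic subspace of $\xi$, the representation $\rho$ is continuous for this group
topology. It therefore extends to a representation of $G_k$ on that subspace, which we
again denote by $\rho$.
\end{rem}

The next proof combines the Alaoglu--Birkhoff argument with G\aa rding's smoothing.

\begin{prop}\label{prop:reg}
In every representation $(\pi,\cH)$ of level $\ell$ the regular vectors are dense.
\end{prop}

\begin{proof}
{\bf Case 1:} $\ell=0$. Let $\xi\in\cH$ and $\eps>0$. Choose $k$ and $\delta_0$ with
$\|\pi(g)\xi-\xi\|\le\eps$ for $\|g-\one\|_k<\delta_0$. Let $E_\delta$ be the closed convex
hull of $\{\pi(g)\xi:\|g-\one\|_k<\delta\}$, and let $\eta_\delta$ be its element of minimal
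norm. Then
\[ \|\zeta-\eta_\delta\|^2\le\|\zeta\|^2-\|\eta_\delta\|^2\quad\mbox{for}\quad\zeta\in E_\delta. \]
It follows that $\eta_\delta$ converges for $\delta\to0$ to some
$\eta\in\bigcap_\delta E_\delta$, and $\|\eta-\xi\|\le\eps$. If $\|g-\one\|_k<\delta$, then
$\pi(g)\eta\in E_\delta$, whence
$\|\pi(g)\eta-\eta\|^2\le4(\|\eta\|^2-\|\eta_\delta\|^2)$. So Remark~\ref{rem:reg}(b)
applies to $\eta$.

Let $\nu$ be a right translate of the measure $\nu_1$ on $G_k$ whose support contains
$\one$. It still satisfies $\|g\nu-\nu\|\le q(g)$. For
$f(\gamma):=\max(\delta-\|\gamma-\one\|_k,0)$, the vector
\[ \zeta:=\Big(\int f\,d\nu\Big)^{-1}\int f(\gamma)\,\pi(\gamma)\eta\,d\nu(\gamma) \]
is close to $\eta$ if $\delta$ is small. Moreover,
\[ \|\pi(g)\zeta-\zeta\|\le c\|g(f\nu)-f\nu\|
\le c\big(\|g-\one\|_k+\|g^{-1}-\one\|_k+q(g)\big). \]
Thus $\zeta$ is regular of order $k+2$.

{\bf Case 2:} $\ell\ne0$. Example~\ref{ex:hw} provides a representation $(\pi_0,\cH_0)$ of
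level $\ell$ with a regular vector $\xi_0\ne0$. The representation
$\rho(g)R=\pi(g)R\pi_0(g)^{-1}$ on the Hilbert--Schmidt operators $\cH_0\to\cH$ has level
zero, and $\pi(g)R\xi_0=(\rho(g)R)\pi_0(g)\xi_0$. Hence $R\xi_0$ is regular whenever $R$ is.
By Case~1, these vectors are dense in $\cH$.
\end{proof}

\section{Approximation by evaluation representations}\label{sec:4}

In this section the measures $\nu_N$ are used twice. They provide almost invariant
vectors in $\pi\otimes\overline\pi$, and they allow us to transfer positive definite
functions from $G$ to finite products of compact groups.

\begin{lem}\label{lem:bekka}
If $\pi$ is a non-zero representation of level $\ell$, then the trivial representation is
weakly contained in $\pi\otimes\overline\pi$.
\end{lem}

\begin{proof}
Realize $\rho:=\pi\otimes\overline\pi$ on the Hilbert--Schmidt operators, and let $R$ be a
regular unit vector, say of order $k$. For $\gamma\in G_k$ put $R_\gamma:=\rho(\gamma)R$. Then
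$F_N:=\int R_\gamma R_\gamma^*\,d\nu_N(\gamma)$ is a positive operator of trace one. The
trace norm of $\pi(g)F_N\pi(g)^{-1}-F_N$ is at most $\|g\nu_N-\nu_N\|$. The Powers--St\o rmer
inequality (\cite[Lemma~4.1]{PSt70}) now gives
\[ \|\rho(g)F_N^{1/2}-F_N^{1/2}\|_{\rm HS}^2\le N^{-1/2}q(g), \]
and the right hand side tends to $0$ uniformly on compact sets.
\end{proof}

\begin{thm}[Approximation Theorem]\label{thm:approx}
Let $S\subseteq\bS^1$ be perfect, let $Z_0\subseteq Z$ be a subgroup and put $L:=K/Z_0$.
For a finite set $\Lambda\subseteq S$, let $\lambda_\Lambda$ be the representation of $G$ on
$L^2(L^\Lambda)$ by left translations through the evaluation map. If $(\rho,\cH)$ is a
representation of $G$ with $\rho(g)=\one$ whenever $g(S)\subseteq Z_0$, then
$\rho\prec\bigoplus_\Lambda\lambda_\Lambda$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:weak} and Proposition~\ref{prop:reg}, it suffices to approximate
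$\varphi(g):=\la\rho(g)\xi,\xi\ra$ for a regular unit vector $\xi$, say of order $k$. We may
assume that $\xi$ is cyclic, and we extend $\rho$ to $G_k$. Fix a compact set
$C\subseteq G$ and $\eps>0$, and choose $\nu=\nu_N$ with $\|g\nu-\nu\|\le\eps$ for $g\in C$.

The continuous function $F(\gamma):=\rho(\gamma)^{-1}\xi$ on $G_k$ satisfies
\begin{equation}\label{eq:F}
\la F(\gamma),F(g\gamma)\ra=\varphi(g)\quad\mbox{for}\quad g\in G,\ \gamma\in G_k.
\end{equation}
By Lemma~\ref{lem:dense}, it is constant on the fibers of the evaluation map
$e_S\colon G_k\to L^S$. Let $Y\subseteq G_k$ be compact with $\nu(Y)>1-\eps$. Then $F|_Y$
factors through a continuous function on the compact subset $e_S(Y)$ of the product
space $L^S$. The Stone--Weierstra\ss{} Theorem provides a finite set $\Lambda\subseteq S$ and
a continuous function $F_0\colon L^\Lambda\to\cH$ with $\|F-F_0\circ e_\Lambda\|\le\eps$ on $Y$.
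After projecting onto the unit ball of $\cH$, we may assume that $\|F_0\|\le1$.

The integral of $\|F-F_0\circ e_\Lambda\|$ is at most $3\eps$ for the measure $\nu$, hence at
most $5\eps$ for the measures $g\nu$, $g\in C$. For the image $\mu$ of $\nu$ on $L^\Lambda$,
formula \eqref{eq:F} therefore yields
\[ \Big|\varphi(g)-\int\la F_0(y),F_0(gy)\ra\,d\mu(y)\Big|\le8\eps\quad\mbox{for}\quad g\in C. \]
We convolve $\mu$ from the right with a probability density concentrated near $\one$. By
uniform continuity of $F_0$, we can arrange that this changes the integral by at most
$\eps$ for all $g$. The new measure has a density $f$ with respect to Haar measure, and
$\|f(g\,\cdot)-f\|_{L^1}\le\eps$ for $g\in C$. Hence
$\|\sqrt{f(g\,\cdot)}-\sqrt f\|_{L^2}\le\sqrt\eps$. The vector
$\eta:=\sqrt f\,F_0\in L^2(L^\Lambda)\otimes\cH$ has the coefficient
\[ \la(\lambda_\Lambda(g)\otimes\one)\eta,\eta\ra
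=\int\la F_0(y),F_0(gy)\ra\sqrt{f(y)f(gy)}\,dy. \]
On $C$ this differs from $\varphi$ by at most $9\eps+\sqrt\eps$.
\end{proof}

For $S=\bS^1$ and $Z_0=\{\one\}$, Theorem~\ref{thm:approx} and the Peter--Weyl Theorem
for the groups $K^\Lambda$ give Theorem~\ref{thm:intro2}.

\section{Local intertwiners}\label{sec:5}

Let $V:=\fk_\C$ and $d:=\dim V$, and let $\sigma_x(g):=\Ad(g(x))$ act on $V$. The aim of
this section is to prove that $\sigma_x\otimes\pi\prec\pi$ for a diffuse representation $\pi$
and every point $x$ of its support. In Subsection~\ref{subsec:5.1} we define the largest
part $P(x)$ of $\sigma_x\otimes\pi$ which can be moved into a multiple of $\pi$ by operators
localized near $x$. Subsection~\ref{subsec:5.2} shows that $P(x)$ vanishes nowhere, and
Subsection~\ref{subsec:5.3} that $P(x)=\one$.

Up to and including Proposition~\ref{prop:full}, $(\pi,\cH)$ is a diffuse representation
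of level $\ell$ with support $S$. We assume that $\cH$ is separable and that the regular
vectors of some fixed order $k$ are dense. We put $\Pi_x:=\sigma_x\otimes\pi$.

\subsection{The projections $P(x)$}\label{subsec:5.1}

For an open set $O\subseteq\bS^1$, let $\cM(O)$ be the von Neumann algebra generated by
the operators $\pi(\exp w)$ with $\supp w\subseteq O$. By \eqref{eq:ad}, it is normalized by
$\pi(\hG)$, and algebras belonging to disjoint sets commute. We define
\[ \cZ_x:=\bigcap_{O\ni x}\cM(O\setminus\{x\}). \]
This algebra commutes with every generator of $\cM(\bS^1\setminus\{x\})$, and the latter
algebra contains $\cZ_y$ for all $y\in\bS^1$. Hence the algebras $\cZ_x$, $x\in\bS^1$,
generate a {\it commutative} von Neumann algebra $\cZ$.

Fix a faithful normal state $\omega$ on $B(\cH)$ and identify $\cZ$ with $L^\infty(\Omega,\bP)$,
in such a way that $\omega$ becomes the expectation $\bE$. Elements $B$ of $B(V)\otimes\cZ$
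are then bounded random matrices. We write $\tr B$ and $|B|=(\tr B^*B)^{1/2}$ for their
pointwise trace and Hilbert--Schmidt norm. For $g\in\hG$, conjugation
$z\mapsto\pi(g)^{-1}z\pi(g)$ is an automorphism $\beta_g$ of $\cZ$. We apply it entrywise to
matrices.

\begin{defn}\label{def:Q}
Let $O$ be an open neighborhood of $x$, let $C\subseteq\hG$ be compact and $\eps>0$. We
write $\cI_x(O,C,\eps)$ for the set of all contractions
$A\colon V\otimes\cH\to\ell^2\otimes\cH$ with matrix entries in $\cM(O\setminus\{x\})$ and
\[ \|(\one\otimes\pi(g))A-A\,\Pi_x(g)\|\le\eps\quad\mbox{for}\quad g\in C. \]
Let $\cQ_x(O,C,\eps)$ be the weak operator closure of $\{A^*A:A\in\cI_x(O,C,\eps)\}$, and
let $\cQ_x$ be the intersection of these sets over all triples $(O,C,\eps)$.
\end{defn}

The set $\cQ_x$ is weakly compact and contains $0$. Its elements are positive
contractions in $B(V)\otimes\cZ_x$ which commute with $\Pi_x$. If a net lies eventually in
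each of the sets $\cQ_x(O,C,\eps)$, then its weak cluster points belong to $\cQ_x$.

\begin{lem}\label{lem:max}
The set $\cQ_x$ has a largest element $P(x)$, and $P(x)$ is a projection.
\end{lem}

\begin{proof}
Choose $P\in\cQ_x$ for which $\bE\tr P$ is maximal, and let $Q\in\cQ_x$. There is a net
$(A_i)$, eventually in each $\cI_x(O,C,\eps)$, with $a_i:=A_i^*A_i\to P$ weakly. Put
$b_i:=(\one-a_i)^{1/2}$.

Let $A_i,A\in\cI_x(O,C,\eps)$. For $g\in C$ we have $\|[\Pi_x(g),a_i]\|\le2\eps$, and
therefore $\|[\Pi_x(g),b_i]\|\le\sqrt{2\eps}$. We identify $\ell^2\oplus\ell^2$ with $\ell^2$.
The column with the entries $A_i$ and $Ab_i$ is then an element of
$\cI_x(O,C,2\eps+\sqrt{2\eps})$. Letting $A^*A$ tend to $Q$, we obtain
\[ a_i+b_iQb_i\in\cQ_x(O,C,2\eps+\sqrt{2\eps}). \]
Along a subnet, $b_iQb_i$ converges weakly to some $R\ge0$, and $P+R\in\cQ_x$. The choice
of $P$ forces $R=0$. Thus $Q^{1/2}b_i\to0$ strongly. From
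\[ 0\le Q(\one-a_i)Q\le Qb_iQ\to0 \]
we get $Q(\one-P)Q=0$, that is, $PQ=Q$. For $Q=P$ this shows that $P$ is a projection,
and then it shows that $Q\le P$ for all $Q\in\cQ_x$.
\end{proof}

Let $\kappa_g(y)$ denote conjugation with $\sigma_y(g)$ on $B(V)$. It preserves $|\cdot|$ and
depends smoothly on $y$. As $P(y)$ commutes with $\Pi_y$, we have
\begin{equation}\label{eq:Pcov}
\beta_g(P(y))=\kappa_g(y)P(y).
\end{equation}

\begin{lem}\label{lem:usc}
The function $h(y):=\bE\tr P(y)$ is upper semicontinuous on $S$. If $h$ is continuous at
$x\in S$ and $y_j\to x$ in $S$, then $P(y_j)\to P(x)$ in probability.
\end{lem}

\begin{proof}
Let $y_j\to x$ with $y_j\ne x$. Since $\sigma_{y_j}\to\sigma_x$ uniformly on compact sets, the
projections $P(y_j)$ lie eventually in each $\cQ_x(O,C,\eps)$. All their weak cluster points
are therefore $\le P(x)$, which proves the semicontinuity. If $h(y_j)\to h(x)$, then
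$P(x)$ is the only cluster point. Projections which converge weakly to a projection
converge strongly.
\end{proof}

\subsection{Intertwiners built from the generators}\label{subsec:5.2}

\begin{prop}\label{prop:seed}
For every $x\in S$, the random projection $P(x)$ is almost surely non-zero.
\end{prop}

\begin{proof}
For $0<\delta<\frac12$, let $I:=\{y:0<|y-x|<\delta\}$. Put $m:=k+2$, and let $E_0$ be the
completion of $C_c^\infty(I,\R)$ in the norm $\|f^{(m)}\|_{L^2}$. We consider the real
Hilbert space $E:=\fk\otimes E_0$. The real linear Hilbert--Schmidt maps $F\colon E\to\cH$
form a Hilbert space $\cK\cong V\otimes(E_0)_\C\otimes\cH$. On it we have the representation
$L(g):=\sigma_x(g)\otimes\one\otimes\pi(g)$, that is,
\[ (L(g)F)(w)=\pi(g)F\big(\Ad(g(x))^{-1}w\big). \]

We define an operator $T$ from $\cH$ to $\cK$ by
\[ (T\xi)(w):=J(w)\xi\quad\mbox{for}\quad w\in C_c^\infty(I,\fk). \]
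Its domain consists of all $\xi$ for which the right hand side is defined and extends to
an element of $\cK$. This operator is closed because the $J(w)$ are closed. The inclusion
of Sobolev spaces $H^{k+2}\to H^{k+1}$ is Hilbert--Schmidt and $H^{k+1}\subseteq C^k$.
By Remark~\ref{rem:reg}(a), the domain of $T$ thus contains the regular vectors of order
$k$, so it is dense. Since $S$ is perfect, $I$ meets $S$, and hence $\ker T=\cH^I=\{0\}$.
Finally, $Tu=(\one\otimes u)T$ for every unitary $u\in\cM(I)'$.

Let $g$ run through a compact set $C$. In what follows, the constants depend on $C$ and
$\ell$, but not on $\delta$. By \eqref{eq:cov}, the operator $T_g:=L(g)^{-1}T\pi(g)$ has the same
domain as $T$, and
\[ (T_g\xi)(w)=J\big(\Ad(g^{-1}g(x))w\big)\xi+i\ell\,\theta_g\big(\Ad(g(x))w\big)\xi. \]
The Poincar\'e inequality gives $\|w^{(m-j)}\|_{L^2}\le\delta^j\|w\|_E$. As the function
$\Ad(g^{-1}g(x))-\one$ vanishes at $x$, the Leibniz rule shows that it acts on $E$ with norm
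at most $c\delta$. We also have $|\theta_g(w)|\le c\|w\|_{L^1}\le c\delta^{m+1/2}\|w\|_E$. Therefore
\[ \|T_g\xi-T\xi\|\le c\delta\|T\xi\|+c|\ell|\,\delta^{m+1/2}\|\xi\|. \]
If $\ell\ne0$, we fix $u,v\in C_c^\infty((0,1),\fk)$ with values in one line and
$\int\la u',v\ra\ne0$, and rescale them to the interval $(x,x+\delta)$. This does not
change the integral, and the rescaled functions have norm at most $c\delta^{1/2-m}$ in $E$.
So \eqref{eq:heis} gives $\delta^{m-1/2}\|\xi\|\le c\|T\xi\|$. For every level we arrive at
\begin{equation}\label{eq:rel}
\|T_g\xi-T\xi\|\le c\delta\|T\xi\|\quad\mbox{for}\quad g\in C.
\end{equation}

Let $U:=U_T\colon\cH\to L^2(0,\infty)\otimes\cK$ be the isometry from Lemma~\ref{lem:square}.
By its definition, $U_{T_g}=(\one\otimes L(g))^{-1}U\pi(g)$. We identify
$L^2(0,\infty)\otimes\cK$ with $V\otimes\ell^2\otimes\cH$. Then $U$ has its entries in $\cM(I)$,
and for small $\delta$, Lemma~\ref{lem:square} and \eqref{eq:rel} give
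\[ \|U\pi(g)-(\sigma_x(g)\otimes\one\otimes\pi(g))U\|\le7c\delta\quad\mbox{for}\quad g\in C. \]
Write $U\xi=\sum_aX_a\otimes U_a\xi$ with an orthonormal basis $(X_a)$ of $\fk$, and define
\[ A\colon V\otimes\cH\to\ell^2\otimes\cH,\qquad A(X_a\otimes\xi):=d^{-1/2}U_a\xi. \]
This is the composition of $\one_V\otimes U$ with a $K$-invariant functional of norm one on
$V\otimes V$. Hence $A\in\cI_x(I\cup\{x\},C,7c\delta)$. The partial trace of $A^*A$ over $V$ is
$d^{-1}\sum_aU_a^*U_a=d^{-1}\one$. A weak cluster point of $A^*A$ for $\delta\to0$ is thus an
element $Q\in\cQ_x$ with $\tr Q=1/d$, and $Q\le P(x)$.
\end{proof}

\subsection{Absorption of the adjoint representation}\label{subsec:5.3}

We shall use the divided differences
\[ f[y_0,\dots,y_s]:=\sum_{i=0}^s\frac{f(y_i)}{\prod_{l\ne i}(y_i-y_l)} \]
of a vector valued function at distinct points of an interval. For smooth $f$ they are
bounded by $\|f^{(s)}\|_\infty$. For every bilinear product they obey the Leibniz rule
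\begin{equation}\label{eq:leib}
(f_1f_2)[y_0,\dots,y_s]=\sum_{i=0}^sf_1[y_i,\dots,y_s]\,f_2[y_0,\dots,y_i].
\end{equation}
A sequence $(B_j)$ of random matrices is {\it tight} if $\sup_j\bP(|B_j|>R)\to0$ for
$R\to\infty$.

\begin{prop}\label{prop:full}
We have $P(x)=\one$ for every $x\in S$.
\end{prop}

\begin{proof}
The points of continuity of an upper semicontinuous function on the compact space $S$
are dense. If the function $h$ from Lemma~\ref{lem:usc} takes its largest possible value
$d$ at these points, then it does so everywhere. We may therefore assume that $h$ is
continuous at $x$. Suppose that $P:=P(x)\ne\one$.

Choose points $y_j\in S\setminus\{x\}$ near $x$ such that $\delta_j:=|y_j-x|$ satisfies
$\delta_{j+1}\le\delta_j/2$. Then $P(y_j)\to P$ in probability. We consider the hermitian
random matrices
\[ \Delta_j^s:=P(\cdot)[y_j,\dots,y_{j+s}]\in B(V)\otimes\cZ. \]

{\bf Step 1:} {\it For $s=k+2$, the sequence $(\Delta_j^s)_j$ is not tight.}
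By Proposition~\ref{prop:seed}, $P$ differs from both $0$ and $\one$ with positive
probability. Since $V$ is irreducible, there is an $X\in\fk$ with $[\ad X,P]\ne0$. Let
$f\in C_c^\infty((-\frac12,\frac12),\R)$ with $f(0)=1$, and put
\[ w_j(y):=\delta_j^{k+1}f\Big(\frac{y-y_j}{\delta_j}\Big)X,\qquad g_j:=\exp w_j. \]
Then $\|w_j\|_k\to0$, so that $\pi(g_j)\to\one$ strongly and
$\|\omega\circ\beta_{g_j}-\omega\|\to0$ on $\cZ$. If $(\Delta_j^s)_j$ were tight, then
$(\beta_{g_j}(\Delta_j^s))_j$ would be tight too, and so would the difference of the two
sequences. But $w_j$ vanishes at $y_{j+1},y_{j+2},\dots$, and \eqref{eq:Pcov} gives
\[ \beta_{g_j}(\Delta_j^s)-\Delta_j^s
=\frac{\delta_j^{k+1}\big([\ad X,P(y_j)]+O(\delta_j)\big)}{\prod_{i=1}^s(y_j-y_{j+i})}. \]
The denominator is $O(\delta_j^{k+2})$, and the bracket tends to $[\ad X,P]\neq0$ in
probability. So this sequence is not tight.

{\bf Step 2:} {\it Normalization of the first divergent difference.}
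Let $r$ be minimal such that $(\Delta_j^r)_j$ is not tight. Then $r\ge1$. There are $\eta>0$
and, for every $M\in\N$, an index $j=j(M)\ge M$ with $\bP(|\Delta_j^r|>M^{r+1})>\eta$. For
this index we define
\[ \mathbf u_M:=\big(M^{r-s}\Delta_j^s\big)_{s=0}^r,\qquad
t_M:=\frac{\Delta_j^r}{|\mathbf u_M|}, \]
where $|\mathbf u_M|$ is the pointwise euclidean norm. Proposition~\ref{prop:seed} gives
$|\Delta_j^0|\ge1$, so that $|\mathbf u_M|\ge M^r\geq M$. Thus $t_M$ is a hermitian random matrix
with $|t_M|\le1$. For every neighborhood $O$ of $x$, its entries lie in
$\cM(O\setminus\{x\})$ once $M$ is large. The differences of order $<r$ are tight, so
$\sum_{s<r}M^{r-s}|\Delta_j^s|\le M^{r+1}$ with probability tending to one. Hence
\begin{equation}\label{eq:big}
\liminf_{M\to\infty}\bE|t_M|^2\ge\eta/4.
\end{equation}

By \eqref{eq:Pcov} and \eqref{eq:leib},
\[ \beta_g(\Delta_j^s)=\kappa_g(y_{j+s})\Delta_j^s+\sum_{i<s}\kappa_g[y_{j+i},\dots,y_{j+s}]\,\Delta_j^i. \]
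For $g$ in a compact set, this leads to the pointwise estimate
\[ |\beta_g(\mathbf u_M)-\kappa_g(x)\mathbf u_M|\le c(\delta_j+M^{-1})\,|\mathbf u_M|. \]
Normalizing both vectors and taking the last component, we find that
$|\beta_g(t_M)-\kappa_g(x)t_M|\le2c(\delta_j+M^{-1})$ almost surely. This means that
\begin{equation}\label{eq:comm}
\|[\Pi_x(g),t_M]\|\to0\quad\mbox{uniformly for $g$ in compact sets.}
\end{equation}

{\bf Step 3:} {\it All four corners of $t_M$ with respect to $P$ tend to zero.}
We apply \eqref{eq:leib} to the identity $P(y)=P(y)P(y)$ and obtain
\[ \Delta_j^r=P(y_{j+r})\Delta_j^r+\Delta_j^rP(y_j)+\sum_{0<i<r}\Delta_{j+i}^{r-i}\Delta_j^i. \]
The last sum is tight. Division by $|\mathbf u_M|\ge M$ shows that $t_M-Pt_M-t_MP\to0$ in
probability. This sequence is bounded, so that, with $P^\perp:=\one-P$,
\[ \bE|Pt_MP|^2\to0\quad\mbox{and}\quad\bE|P^\perp t_MP^\perp|^2\to0. \]
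For the other two corners we use the maximality of $P$. Fix $(O,C,\eps)$. By
\eqref{eq:comm}, for large $M$ the map $A\mapsto At_M$ sends $\cI_x(O,C,\eps)$ into
$\cI_x(O,C,2\eps)$. Hence $t_MPt_M\in\cQ_x(O,C,2\eps)$. Every weak cluster point of the
sequence $t_MPt_M$ thus belongs to $\cQ_x$ and is $\le P$. We conclude that
\[ \bE|P^\perp t_MP|^2=\bE|Pt_MP^\perp|^2=\bE\tr(P^\perp t_MPt_MP^\perp)\to0. \]
Altogether $\bE|t_M|^2\to0$, which contradicts \eqref{eq:big}.
\end{proof}

\begin{thm}[Absorption Theorem]\label{thm:abs}
Let $\pi$ be any diffuse representation of $\hG$, with support $S$. Then
\[ \sigma_{x_1}\otimes\cdots\otimes\sigma_{x_m}\otimes\pi\prec\pi
\quad\mbox{for all}\quad x_1,\dots,x_m\in S. \]
\end{thm}

\begin{proof}
By Lemma~\ref{lem:weak} and transitivity, it suffices to treat one point $x$. By
Proposition~\ref{prop:reg} and Zorn's Lemma, $\pi$ is a direct sum of cyclic representations
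generated by regular vectors. The summands are diffuse with support $S$. They are
separable, and by Remark~\ref{rem:reg}(a) each has a dense space of regular vectors of a
fixed order. So we may assume that Proposition~\ref{prop:full} applies to $\pi$.

There is then a net $(A_i)$, eventually in each $\cI_x(O,C,\eps)$, with $A_i^*A_i\to\one$
weakly, hence strongly. For $\zeta\in V\otimes\cH$ it follows that
\[ \la(\one\otimes\pi(g))A_i\zeta,A_i\zeta\ra\to\la\Pi_x(g)\zeta,\zeta\ra \]
uniformly on compact sets. Thus $\Pi_x\prec\pi$.
\end{proof}

\section{Proof of the main theorem}\label{sec:6}

We now combine approximation and absorption. In view of Lemma~\ref{lem:diffuse}, the
following statement contains Theorem~\ref{thm:intro}.

\begin{thm}\label{thm:main}
Let $\pi$ be a diffuse representation of $\hG$ with support $S$ and central character
$\chi$. For every representation $\rho$ of $\hG$, the following conditions are equivalent:
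\begin{itemize}
\item[\rm(i)] $\rho\prec\pi$.
\item[\rm(ii)] $\|\rho(a)\|\le\|\pi(a)\|$ for every element $a$ of the group algebra $\C[\hG]$.
\item[\rm(iii)] $\rho(g)=\chi(g)\one$ for every $g\in Z_S$.
\end{itemize}
\end{thm}

\begin{proof}
(i) $\Rightarrow$ (ii): The inequality $\varphi(a^*a)\le\|\pi(a)\|^2\varphi(\one)$ holds for the
positive definite coefficients of $\pi$. It passes to sums and to pointwise limits.

(ii) $\Rightarrow$ (iii): Take $a=g-\chi(g)\one$.

(iii) $\Rightarrow$ (i): The representation $\rho\otimes\overline\pi$ is trivial on $Z_S$, which
contains $\T$. So it is a representation of $G$, and Theorem~\ref{thm:approx} applies to it
with $Z_0=Z$. Together with Lemmas~\ref{lem:bekka} and \ref{lem:weak}, this gives
\[ \rho\ \prec\ \rho\otimes\overline\pi\otimes\pi\ \prec\
\bigoplus_{\Lambda\subseteq S}\lambda_\Lambda\otimes\pi, \]
where $\lambda_\Lambda$ acts on $L^2((K/Z)^\Lambda)$. The adjoint representation of $K/Z$ is
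faithful and self-dual, so every irreducible representation of $K/Z$ occurs in one of
its tensor powers. Hence $\lambda_\Lambda$ is a direct sum of subrepresentations of tensor
products of the $\sigma_x$, $x\in\Lambda$. Theorem~\ref{thm:abs} now shows that
$\lambda_\Lambda\otimes\pi\prec\pi$.
\end{proof}

\begin{cor}\label{cor:class}
Support and central character define a bijection from the weak equivalence classes of
diffuse representations with central character onto the disjoint union of the following
two sets:
\begin{itemize}
\item[\rm(a)] the pairs consisting of a level $\ell\in\Z$ and a character of $Z$;
\item[\rm(b)] the pairs consisting of a perfect set $S\ne\bS^1$ and a character of $C(S,Z)$.
\end{itemize}
For $\pi$ and $\rho$ in the same class, $\pi(g)\mapsto\rho(g)$ extends to an isomorphism of the
$C^*$-algebras generated by $\pi(\hG)$ and $\rho(\hG)$.
\end{cor}

\begin{proof}
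Weakly equivalent representations define the same norm on $\C[\hG]$, so they have the
same support and the same central character. The converse and the last assertion follow
from Theorem~\ref{thm:main}. The range was determined after Lemma~\ref{lem:diffuse} and in
Examples~\ref{ex:hw} and \ref{ex:dipole}.
\end{proof}

At non-zero level no assumption on the representations remains.

\begin{cor}\label{cor:level}
Two representations of $\hG$ of the same level $\ell\ne0$ are weakly equivalent if and only
if the same characters of $Z$ occur in them. Every irreducible representation of level
$\ell>0$ is weakly equivalent to $\pi_{\ell,\lambda}$ for exactly one weight $\lambda$ which is
minuscule or zero. For $\ell<0$ the same holds with $\overline{\pi_{-\ell,\lambda}}$.
\end{cor}

\begin{proof}
Decompose under the finite central subgroup $Z$, and use Lemma~\ref{lem:diffuse}(a),
Theorem~\ref{thm:main} and Example~\ref{ex:hw}.
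\end{proof}

\begin{ex}
By Example~\ref{ex:energy}, the energy representation is weakly equivalent to each of the
representations $\pi_{\ell,\lambda}\otimes\overline{\pi_{\ell,\lambda}}$, and to every faithful factor
representation of $G/Z$. Each of them weakly contains all representations of $G/Z$.
\end{ex}

\begin{rem}
Apart from the trivial ones, the factor representations not covered by
Corollary~\ref{cor:class} are those of level zero whose support has an isolated point. They
may occur as $\rho$ in Theorem~\ref{thm:main}, and Theorem~\ref{thm:intro2} applies to them,
but we do not classify them. Support and central character are not sufficient in this
case, as the evaluation representations at a single point show.
\end{rem}

\section{Relations to completely positive functions on the ball}\label{sec:7}

Let $\K\in\{\C,\bH\}$ and $K\subseteq\U_n(\K)$. We regard $\cA:=C^\infty(\bS^1,M_n(\K))$ as a
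real involutive algebra with the norm $p(a)=\|a\|_\infty$ and the open unit ball
$\ball(\cA,p)$. Then $G\subseteq\U(\cA)$, with equality for $K=\U_n(\bH)$. A function
$\varphi$ on the ball is {\it completely positive} if the matrix $(\varphi(a_{ij}))$ is positive
whenever $(a_{ij})$ has its entries in the ball and is a sum of matrices $B^*B$ over $\cA$.
By the main theorem of \cite{BN15}, a bounded function on $\ball(\cA,p)$ is completely
positive if and only if it is positive definite and analytic. Moreover, the bounded
analytic representations of the ball correspond to the representations of the
$C^*$-algebra $e^{C^*(\cA,p)}$. This is the $c_0$-direct sum of the symmetric tensor powers
of the enveloping $C^*$-algebra, and $\U(\cA)$ acts on it by unitary multipliers.

\begin{cor}\label{cor:ball}
{\rm(a)} A continuous function $G\to\C$ is positive definite if and only if it can be
approximated, uniformly on compact sets, by restrictions of $p$-continuous polynomials on
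$\cA$ which are completely positive on $\ball(\cA,p)$.

{\rm(b)} Every representation of $G$ extends to the $C^*$-algebra generated by $G$ in the
multiplier algebra of $e^{C^*(\cA,p)}$.
\end{cor}

\begin{proof}
We view $M_n(\bH)$ as a subalgebra of $M_{2n}(\C)$. Let $\Theta$ be a finite tensor product
of the real linear $*$-representations $a\mapsto a(x)$ and $a\mapsto\overline{a(x)}$, with
$x\in\bS^1$. It is a $p$-continuous polynomial $*$-representation of the semigroup
$(\cA,\cdot)$. Its coefficients $\la\Theta(\cdot)\xi,\xi\ra$ are therefore completely positive
on the ball, and $\Theta|_G$ is obtained from a representation of $e^{C^*(\cA,p)}$. Every
irreducible representation of a group $K^\Lambda$ occurs in some $\Theta|_G$. So
Theorem~\ref{thm:intro2} yields the approximation in (a). It also yields (b), because weak
containment implies the inequality of norms on $\C[G]$.

Conversely, a completely positive polynomial is positive definite on the ball, hence on
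its closure, and positive definiteness passes to limits.
\end{proof}

The passage to limits in (a) cannot be avoided. The boundary value of a bounded
completely positive function is a uniformly convergent series of $p$-continuous
polynomials. The positive definite function $g\mapsto\exp(-\int|g'g^{-1}|^2)$, which belongs
to an energy representation, is not $p$-continuous.

\appendix
\section{Two perturbation estimates}

The first estimate is a standard quantitative form of the Feldman--H\'ajek Theorem.

\begin{lem}\label{lem:gauss}
Let $W$ be white noise over a separable real Hilbert space $H$. Let $b\in H$, let $B_0$ be
an orthogonal operator, and let $B-B_0$ be Hilbert--Schmidt. Then the laws of $W$ and $BW+b$
have distance at most $12(\|B-B_0\|_{\rm HS}+\|b\|)$.
\end{lem}

\begin{proof}
We may assume that $\|B-B_0\|_{\rm HS}\le\frac16$. The covariance of $BW+b$ is
$BB^*=\one+R$ with $\|R\|_{\rm HS}\le3\|B-B_0\|_{\rm HS}\le\frac12$. It suffices to compare the
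finite dimensional marginals, and compression does not increase $\|R\|_{\rm HS}$ or $\|b\|$.
In finite dimension, the relative entropy of the two Gaussian measures is
\[ \tfrac12\big(\|b\|^2+\tr(R-\log(\one+R))\big)\le\tfrac12\big(\|b\|^2+\|R\|_{\rm HS}^2\big). \]
By Pinsker's inequality, their distance is at most $\|b\|+\|R\|_{\rm HS}$.
\end{proof}

The second estimate replaces the polar decomposition of a closed operator by a square
function, which is stable under relatively small perturbations.

\begin{lem}\label{lem:square}
For a closed, densely defined, injective operator $T$ from $\cH$ to $\cK$, the formula
\[ (U_T\xi)(s):=T(\one+sT^*T)^{-1}\xi,\qquad s>0, \]
defines an isometry $U_T\colon\cH\to L^2(0,\infty)\otimes\cK$. Let $T'$ be another such operator
with the same domain, and assume that $\|T'\xi-T\xi\|\le\eps\|T\xi\|$ for some
$\eps\le\frac12$ and all $\xi$ in this domain. Then $\|U_{T'}-U_T\|\le7\eps$.
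\end{lem}

\begin{proof}
The first assertion follows from the Spectral Theorem and
$\int_0^\infty t(1+st)^{-2}\,ds=1$ for $t>0$. Fix $s>0$ and $\xi\in\cH$, and put
$\eta:=(\one+sT^*T)^{-1}\xi$ and $\eta':=(\one+sT'^*T')^{-1}\xi$. For every $\zeta$ in the common
domain,
\[ \la\eta,\zeta\ra+s\la T\eta,T\zeta\ra=\la\xi,\zeta\ra=\la\eta',\zeta\ra+s\la T'\eta',T'\zeta\ra. \]
For $\zeta=\eta'-\eta$ this gives
\[ \|\zeta\|^2+s\|T'\zeta\|^2=s\big(\la T\eta,T\zeta\ra-\la T'\eta,T'\zeta\ra\big)
\le3\eps s\|T\eta\|\|T\zeta\|\le6\eps s\|T\eta\|\|T'\zeta\|. \]
Hence $\|T'\zeta\|\le6\eps\|T\eta\|$, and $\|T'\eta'-T\eta\|\le7\eps\|T\eta\|$. Squaring and
integrating over $s$ completes the proof.
\end{proof}

\end{document}
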